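\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Illumination of Arbitrary Polygons by Point Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in any polygonal billiard, with no condition on the angles and with holes and slits allowed, the points not illuminated by a given point source form a set of box dimension zero. Moreover, two point sources suffice to illuminate the whole polygon. The method also shows that every polygon has at least $T^{2-o(1)}$ generalised diagonals of length at most $T$.
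\end{abstract}

\section{Introduction}

A billiard trajectory in a polygon is also the path of a light ray in a room with mirrored walls. The illumination problem, attributed to Straus and popularised by Klee \cite{Klee}, asks which points of such a room are reached by the light of one lamp.

Let $Q$ be a polygon. A point $x\in Q$ \textit{illuminates} $z\in Q$ if some billiard trajectory joins $x$ to $z$ without meeting a vertex in between. The points not illuminated by $x$ form the \textit{dark set} $\CD(x)$. A set has \textit{box dimension zero} if, for every $\eta>0$ and all small $\rho>0$, it can be covered by at most $\rho^{-\eta}$ discs of radius $\rho$. Such a set has zero area, zero length and Hausdorff dimension zero. Our purpose is to establish the following result.

\begin{theorem*}
Let $Q$ be any polygon and let $x$ be any point of $Q$.
\begin{enumerate}
\item The dark set $\CD(x)$ has box dimension zero.
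\item For every $x'$ outside a set of Hausdorff dimension zero, the two points $x$ and $x'$ together illuminate every point of $Q$.
\end{enumerate}
\end{theorem*}

Straight walls are essential: the curved room of Penrose \cite{Penrose} has dark regions of positive area wherever the lamp is placed. In a polygon the dark set need not be empty, as Tokarsky \cite{Tokarsky} showed; see \cite{dWT} for recent examples. The second lamp in (2) therefore cannot be dropped.

When all angles are rational multiples of $\pi$, Leli\`evre, Monteil and Weiss \cite{LMW} proved that $\CD(x)$ is finite, and Wolecki \cite{Wolecki} proved that only finitely many pairs of points fail to illuminate each other. These proofs rest on the classification of orbit closures of compact translation surfaces. An irrational polygon does not unfold to such a surface, and the irrational case was raised as a question in \cite{HST}. The billiard flow is ergodic in a residual set of polygons \cite{KMS}, and a recent preprint proves ergodicity for all irrational triangles \cite{OpenAI}, but the rays from one point form a null set for this flow. To our knowledge, it was not known for a general polygon that $\CD(x)$ has zero area. We do not decide whether $\CD(x)$ is always finite, or whether one well-chosen lamp always suffices.

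Our approach comes from the coding of trajectories. Galperin, Kr\"uger and Troubetzkoy \cite{GKT} showed that a non-periodic sequence of edges codes at most one trajectory, and Li \cite{Li} extended this to polygons with holes. The underlying fact is that a non-periodic strip of parallel trajectories is eventually cut by a vertex. We prove a quantitative statement in the opposite direction: most strips of width $s$ issuing from a given point survive for a time $s^{-1+o(1)}$. This also determines how fast the coding separates the trajectories leaving a vertex. Recall that a \textit{generalised diagonal} is a trajectory joining two vertices.

\begin{theorem}\label{thm:coding}
Let $o$ be a vertex of any polygon $Q$. The generalised diagonals from $o$ of length at most $T$ cut the angle at $o$ into intervals. Let $I_T(a)$ be the interval containing the direction $a$. Then
\[\frac{\log|I_T(a)|}{\log T}\longrightarrow-2\quad\text{in measure as }T\to\infty.\]
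In particular, for every $\eta>0$ and all large $T$, there are at least $T^{2-\eta}$ generalised diagonals of length at most $T$. If $Q$ is convex, the number $p(n)$ of words of length $n$ in the edge coding satisfies $p(n)\geq n^{3-\eta}$ for all large $n$.
\end{theorem}

The exponents $2$ and $3$ are those of rational polygons \cite{Masur88,Masur90,CHT}, so they cannot be improved. For arbitrary polygons, Troubetzkoy \cite{Tr} proved that $p(n)$ grows at least quadratically. Kr\"uger, Nogueira and Troubetzkoy \cite{KNT} obtained the exponents $2$ and $3$ along a subsequence, for a residual set of polygons.

The analytic input is an energy inequality for angular Fourier modes (Lemma \ref{lem:energy}), which is not new. It belongs to the calculus of Guillemin and Kazhdan \cite{GK} and of Pestov and Uhlmann \cite{PU}. Forni and Moll \cite{FM} developed the Fourier analysis on flat cone surfaces, and a form of the inequality is the energy estimate of \cite{OpenAI}. The new idea is to use it with its sharp constant, over many scales at once. We construct a function with a logarithmic peak at each vertex and at the source. By capacity, its energy per scale is at least the measure of \textit{all} rays from these points. By the energy inequality, it is at most the measure of those rays whose strips survive. The constants in the two bounds agree, so nearly all strips survive, including nearly all those from the source.

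Section \ref{sec:double} introduces the geometric objects and states the survival estimate, Proposition \ref{prop:main}. Section \ref{sec:energy} contains the energy inequality, and Section \ref{sec:cutoff} constructs the functions to which we apply it. Proposition \ref{prop:main} and Theorem \ref{thm:coding} are proved in Section \ref{sec:survival}, and the main theorem in Section \ref{sec:proof}. One computation is deferred to the appendix.

\section{The Double of a Polygon and Free Rectangles}\label{sec:double}

By a \textit{polygon} we mean the completion, for its path metric, of a bounded connected open subset of $\R^2$ whose boundary is a finite union of segments. Holes and slits are thus allowed, and the two sides of a slit are different edges.

Gluing two copies of $Q$ along their edges gives a closed, connected, oriented surface $S$, which is flat except for cone points at the vertices. Its geodesics project to billiard trajectories. We rescale $S$ to have area $1$, and write $D(z,r)$ for its metric discs.

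Fix a source $x\in S$. Let $\Sigma$ consist of $x$ and the vertices; we call these the \textit{marked points}. Choose $r_0<1/2$ such that the discs $D(o,2r_0)$, $o\in\Sigma$, are disjoint Euclidean cones. Let $\alpha_o$ be the total angle at $o$. The \textit{rays} from the marked points form the set
\[\CR=\bigsqcup_{o\in\Sigma}\R/\alpha_o\Z,\qquad\text{of measure}\quad\alpha=\sum_{o\in\Sigma}\alpha_o.\]
Constants $C$ and $c$ depend only on $S$ and $r_0$, and constants $C_S$ only on $S$.

Let $V$ be the unit tangent bundle of $S\setminus\Sigma$. In a flat chart its points are pairs $(z,\theta)$, and the geodesic flow preserves the measure $d\mu=dz\,d\theta$. The \textit{flip} $\iota(z,\theta)=(z,\theta+\pi)$ reverses the flow.

Let $a$ be a ray from $o$, and let $a(t)$ be its point at distance $t$. Map the half-disc $\{t\geq0,\ t^2+y^2<r_0^2\}$ to the cone at $o$ by sending the radius of polar angle $\beta$ to the ray $a+\beta$. For $|y|<r_0$, start at $(0,y)$ in the direction of the $t$-axis and follow the geodesic for a time $t$. We denote the resulting vector by $[a,t,y]$.

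\begin{definition}
Let $J\subset(-r_0,r_0)$ be an open interval containing $0$. The rectangle $(0,T)\times J$ is \textit{free} for $a$ if none of the trajectories $t\mapsto[a,t,y]$, $y\in J$, meets $\Sigma$ for $0<t<T$.
\end{definition}

A free rectangle is an unfolded strip of parallel trajectories, and it maps to $S\setminus\Sigma$ by a local isometry. For $s<r_0/2$, consider the cross-section
\[\Gamma_s=\{[a,0,y]\mid a\in\CR,\ 0<|y|<s\}.\]
A trajectory visits $\Gamma_s$ when it makes its closest approach to a marked point, at a distance less than $s$. Clearly $\iota\Gamma_s=\Gamma_s$.

\begin{lemma}\label{lem:coordinates}
Let $s<r_0/2$.
\begin{enumerate}
\item For $0<|y|<s$, the trajectory from $[a,0,y]$ avoids $\Sigma$ and $\Gamma_s$ for $0<t<T$ if and only if $(0,T)\times(y-s,y+s)$ is free for $a$.
\item A vector whose past meets $\Gamma_s$ can be written uniquely as $[a,t,y]$, where $[a,0,y]$ is its last visit to $\Gamma_s$. In these coordinates $d\mu=da\,dt\,dy$.
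\item The map $(a,t,y)\mapsto[a,t,y]$ is injective and measure preserving on the set of triples with $|y|<s/2$ and $t>0$ for which $(0,T)\times(-s,s)$ is free for some $T>t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend the rectangle in (1) for as long as it is free. It stops when its front side contains a marked point. This happens exactly when the middle trajectory hits that point or passes it at a distance less than $s$. This gives (1).

A vector of $\Gamma_s$ determines $a$ and $y$, and successive visits are at least $r_0$ apart in time, so the coordinates in (2) are unique. Near the marked point they are given by $z=(t+iy)e^{ia}$ and $\theta=a$, with Jacobian $1$. Invariance of $\mu$ gives (2).

In (3), statement (1) shows that $(a,t,y)$ are the coordinates of the last visit to $\Gamma_{s/2}$. If $y=0$, the past ends at a marked point without such a visit, and this again determines $a$ and $t$.
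\end{proof}

To find out where the rays go, we measure their length with a weight.

\begin{definition}
An \textit{$\eps$-weight} is a function $\varphi:S\to[\eps,1/\eps]$ such that $\int_S\varphi=1$ and $\log\varphi$ is $(1/\eps)$-Lipschitz. The \textit{mass} of a segment is the integral of $\varphi$ along it, and
\[m_a(t)=\int_0^t\varphi(a(t'))\,dt'.\]
Let $F(s,M)$ be the set of rays $a$ for which $(0,T)\times(-s,s)$ is free for some $T$ with $m_a(T)=M$. Put $P(s,M)=|F(s,M)|$.
\end{definition}

The sets $F(s,M)$ shrink when $s$ or $M$ increases. For the weight $\varphi=1$, mass is length, and Lemma \ref{lem:coordinates}(3) gives
\begin{equation}\label{eq:volume}
P(s,T)\leq\frac{2\pi}{sT}.
\end{equation}
Thus few strips of width $s$ survive much longer than $1/s$. Our central estimate is a converse, valid for all weights.

\begin{proposition}\label{prop:main}
There is a constant $C_0$, depending only on $S$, with the following property. Let $A\geq8$ and $0<\delta\leq1/2$, and let $\eps$ be small enough in terms of $S$, $r_0$, $A$ and $\delta$. Then for every $\eps$-weight,
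\[\frac1\ell\int_{\eps^A}^{\eps^4}P(s,s^{\delta-1})\,\frac{ds}{s}\geq\alpha-\frac{C_0}{\sqrt A},\qquad\text{where }\ell=(A-4)\log\frac1\eps.\]
\end{proposition}

It will matter that the error $C_0/\sqrt A$ does not depend on $\delta$.

\section{An Energy Inequality}\label{sec:energy}

In a flat chart, let $\partial$ and $\bar\partial$ be the Cauchy--Riemann operators in $z$. The vector fields
\[X=e^{i\theta}\partial+e^{-i\theta}\bar\partial,\qquad Y=ie^{i\theta}\partial-ie^{-i\theta}\bar\partial\]
are globally defined on $V$ and preserve $\mu$. In the coordinates $[a,t,y]$ they are $\partial_t$ and $\partial_y$.

Expand a function on $V$ as $u=\sum_nu_n(z)e^{in\theta}$. We write $\ol u=u_0$ for its average over the directions, which is a function on $S$. The \textit{Hilbert transform} $H$ multiplies $u_n$ by $-i\sgn(n)$. On each fibre it is the principal value convolution with $\frac1{2\pi}\cot(\theta/2)$.

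Call a real function $u$ \textit{admissible} if $u$, $Xu$ and $Yu$ belong to $L^2(\mu)$ and $u$ is constant over a neighbourhood of $\Sigma$. No regularity in $\theta$ is required. For admissible $u$ and $w$, put
\[B(u,w)=\langle Xu,HYw\rangle,\]
where the inner product is that of $L^2(\mu)$.

\begin{lemma}\label{lem:energy}
Every admissible function $u$ satisfies
\[\pi\int_S|\nabla\ol u|^2\leq B(u,u)\qquad\text{and}\qquad HYu-YHu=X\ol u+\ol{Xu}.\]
\end{lemma}
\begin{proof}
After subtracting a constant, each $u_n$ is a compactly supported section of a flat unitary line bundle over $S\setminus\Sigma$. Integration by parts therefore gives $\int_S|\partial u_n|^2=\int_S|\bar\partial u_n|^2$. Call this number $e_n$; the sum of the $e_n$ is finite. We have
\[(Xu)_n=\partial u_{n-1}+\bar\partial u_{n+1},\qquad(HYu)_n=\sgn(n)\,(\partial u_{n-1}-\bar\partial u_{n+1}).\]
By Parseval's identity,
\[B(u,u)=2\pi\sum_n\sgn(n)(e_{n-1}-e_{n+1})=2\pi(2e_0+e_1+e_{-1}).\]
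Since $4e_0=\int_S|\nabla\ol u|^2$, this proves the inequality. Next,
\[(YHu)_n=\sgn(n-1)\,\partial u_{n-1}-\sgn(n+1)\,\bar\partial u_{n+1}.\]
Hence $HYu-YHu$ has only the modes $1$, $-1$ and $0$, with coefficients $\partial u_0$, $\bar\partial u_0$ and $(Xu)_0$. This is the second formula.
\end{proof}

Given an $\eps$-weight $\varphi$, put
\[\|f\|_+^2=\int f^2\varphi\,d\mu,\qquad\|f\|_-^2=\int f^2\varphi^{-1}\,d\mu.\]
On each fibre, $\varphi$ is constant and $H$ has norm $1$. Therefore
\begin{equation}\label{eq:dual}
|\langle f,Hg\rangle|\leq\|f\|_-\|g\|_+.
\end{equation}

We also need two classical facts about $f\in H^1(S)$. First, suppose $f$ has mean values $c_1$ and $c_2$ on the circles of radii $r_1<r_2$ about the apex of a cone of angle $\alpha_o$. The Cauchy--Schwarz inequality along the radii gives
\begin{equation}\label{eq:annulus}
\int_{r_1<r<r_2}|\nabla f|^2\geq\frac{\alpha_o(c_1-c_2)^2}{\log(r_2/r_1)}.
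\end{equation}
Second, $S$ is bi-Lipschitz to a smooth closed connected surface. Trudinger's inequality \cite{Trudinger} thus gives $\|f-\int_Sf\|_{L^q}\leq C_S\sqrt q\,\|\nabla f\|_{L^2}$ for $q\geq2$. For $q=\log(1/\eps)$, the norm of $\varphi$ in the dual space of $L^q$ is at most $\eps^{-1/q}=e$. Hence, for $\eps<e^{-2}$,
\begin{equation}\label{eq:trudinger}
\Big|\int_Sf\varphi-\int_Sf\Big|\leq C_S\sqrt{\log(1/\eps)}\,\|\nabla f\|_{L^2}.
\end{equation}

\section{Cut-off Functions at Different Scales}\label{sec:cutoff}

In this section $A$ and $\delta$ are fixed as in Proposition \ref{prop:main}, the number $\eps$ is small, and $\varphi$ is an $\eps$-weight. The scales $s$ and $s'$ lie in $[\eps^A,\eps^4]$. We set
\[M_s=e^hs^{\delta-1},\]
where $h\geq0$ will be chosen in Section \ref{sec:survival}. All estimates are uniform in $h$ and $\varphi$. Note that $M_s\geq\eps^{-2}$, and that $\varphi$ varies by a factor $1+o(1)$ over distances $O(s)$.

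Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. Fix also a smooth even probability density $\kappa$ supported in $(-1/4,1/4)$, and put $\psi=\kappa*\mathbf1_{[-1,1]}$. The function $\psi$ is even, is supported in $(-5/4,5/4)$, and satisfies $\psi(0)=1$.

\paragraph{Construction.}

In the coordinates of the last visit to $\Gamma_s$, put
\[v_s^+([a,t,y])=\chi\big(m_a(t)/M_s\big),\]
and put $v_s^+=0$ if there is no such visit. Let $v_s=\max(v_s^+,v_s^+\circ\iota)$.

The function $v_s$ equals $1$ within time $\eps M_s/2$ of each visit to $\Gamma_s$. In particular it equals $1$ almost everywhere over the discs $D(o,s)$, $o\in\Sigma$. It is Lipschitz along almost every trajectory, and $|Xv_s|\leq C\varphi/M_s$. By Lemma \ref{lem:coordinates}(2), the set where $v_s\neq0$ has $\varphi\mu$-measure at most $CsM_s$.

We smooth $v_s$ in the transverse direction. With $\phi^\perp$ denoting the flow of $Y$, let
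\begin{equation}\label{eq:average}
u_s=\int v_s\circ\phi^\perp_{sy}\ \kappa(y)\,dy.
\end{equation}
Then $u_s=1$ over the discs $D(o,s/2)$. At distance more than $s/4$ from $\Sigma$, the operation \eqref{eq:average} is an ordinary convolution in an unfolded disc. So it commutes with $X$, and a derivative along $Y$ can be put on $\kappa$ at the cost of a factor $C/s$. The operation is also bounded for both norms $\|\cdot\|_\pm$. It follows that $u_s$ is admissible, that $0\leq u_s\leq1$ and $u_s\circ\iota=u_s$, and that
\begin{equation}\label{eq:norms}
\begin{aligned}
\|u_s\|_+^2\leq\int u_s\varphi\,d\mu&\leq CsM_s,&\qquad\|Yu_s\|_+^2&\leq CM_s/s,\\
\|Xu_s\|_-^2&\leq Cs/M_s,&\|YXu_s\|_-^2&\leq C/(sM_s).
\end{aligned}
\end{equation}

\paragraph{Distant scales.}

Since $sM_s$ decreases as $s\to0$, distant scales interact weakly.

\begin{lemma}\label{lem:far}
We have $|B(u_s,u_{s'})|\leq C\min(s/s',s'/s)^{\delta/2}+C\eps$.
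\end{lemma}
\begin{proof}
If $s\leq s'$, then \eqref{eq:dual} and \eqref{eq:norms} give
\[|B(u_s,u_{s'})|\leq C\Big(\frac{sM_{s'}}{s'M_s}\Big)^{1/2}=C(s/s')^{1-\delta/2}.\]
Taking $s=s'$ and using Lemma \ref{lem:energy}, we obtain $\int_S|\nabla\ol u_{s'}|^2\leq C$ at every scale.

Now let $s>s'$. Since $Xu_{s'}$ changes sign under $\iota$, its average over the directions vanishes. The second formula of Lemma \ref{lem:energy} and an integration by parts yield
\[B(u_s,u_{s'})=-\langle YXu_s,Hu_{s'}\rangle+\langle Xu_s,X\ol u_{s'}\rangle.\]
There is no boundary term, because $Xu_s$ vanishes near $\Sigma$. The first term is bounded by $C(s'M_{s'}/sM_s)^{1/2}=C(s'/s)^{\delta/2}$. The second is bounded by
\[C\eps^{-1/2}\|Xu_s\|_-\leq C\eps^{-1/2}s^{3/4}\leq C\eps.\qedhere\]
\end{proof}

\paragraph{Neighbouring scales.}

For comparable scales we need the actual value of $B$. Let $\hat\psi(\xi)=\int\psi(y)e^{-i\xi y}\,dy$, and for $\tau>0$ define
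\[j(\tau)=-\int_0^\infty\chi'(m)\,\chi(\tau^{1-\delta}m)\,dm,\qquad k(\tau)=\frac1{2\pi}\int_\R\tau|\xi|\,\hat\psi(\xi)\hat\psi(\tau\xi)\,d\xi.\]
Integration by parts gives $j(\tau)+j(1/\tau)=1$. A change of variable gives $k(1/\tau)=k(\tau)$, and hence $|k(\tau)|\leq C\min(\tau,1/\tau)$. Fourier inversion gives $\int_0^\infty k(\tau)\,d\tau/\tau=\pi\psi(0)^2=\pi$. Consequently, for $L\geq1$,
\begin{equation}\label{eq:constant}
\int_{1/L}^L2j(\tau)k(\tau)\,\frac{d\tau}\tau=\int_{1/L}^Lk(\tau)\,\frac{d\tau}\tau=\pi+O(1/L).
\end{equation}
This is the same constant $\pi$ as in Lemma \ref{lem:energy}.

\begin{lemma}\label{lem:near}
Let $L\geq1$ and $\lambda\geq100L$, and let $\eps$ be small in terms of $L$ and $\lambda$. Put
\[\omega(s)=P(s/\lambda,M_s/\lambda)-P(\lambda s,\lambda M_s)+1/\lambda.\]
If $s'=\tau s$ with $1/L\leq\tau\leq L$, then
\[\big|B(u_s,u_{s'})-2j(\tau)k(\tau)P(\lambda s,\lambda M_s)\big|\leq C_L\sqrt{\omega(s)},\]
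where $C_L$ depends only on $S$, $r_0$ and $L$.
\end{lemma}

When $\omega(s)$ is small, nearly every strip is either cut very early or free on a much larger scale. The strips of the first kind contribute almost nothing. Those of the second kind are so far apart that each can be treated as if it were alone in the plane. The details are in the appendix.

\section{Survival of Strips}\label{sec:survival}

\begin{proof}[Proof of Proposition \ref{prop:main}]
All integrals in $s$ are taken over $[\eps^A,\eps^4]$, so that $\int ds/s=\ell$. Put
\[U=\int u_s\,\frac{ds}s,\qquad E=\int_S|\nabla\ol U|^2.\]
We choose $h$, and then estimate $E$ from both sides. The numbers $L$ and $\lambda$ below will not depend on $\eps$ or $\varphi$.

\medskip\noindent\textit{Choice of $h$.}
Let $K=\sqrt{\log(1/\eps)}$. Regard $P(s,e^hs^{\delta-1})$ as a function of $(\log s,h)$, with values in $[0,\alpha]$. The first two terms of $\omega(s)$ are the translates of this function by $\mp(1,2-\delta)\log\lambda$. When their difference is integrated over a rectangle with sides $\ell$ and $K$, everything cancels except near the boundary. Thus
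\[\int_0^K\!\!\int\Big(\omega(s)-\frac1\lambda\Big)\frac{ds}s\,dh\leq C(\ell+K)\log\lambda.\]
For small $\eps$ we can therefore fix $h\in[0,K]$ with $\int\omega(s)\,ds/s\leq2\ell/\lambda$.

\medskip\noindent\textit{Upper bound.}
Write $B(U,U)$ as the double integral of $B(u_s,u_{s'})$. Apply Lemma \ref{lem:far} when $s'/s\notin[1/L,L]$, and also when $s$ is within a factor $L$ of an end of its range. Apply Lemma \ref{lem:near} and \eqref{eq:constant} to the rest. This gives
\[\pi E\leq B(U,U)\leq\pi\int P(\lambda s,\lambda M_s)\,\frac{ds}s+\Big(\frac C{\delta L^{\delta/2}}+\frac{C_L}{\sqrt\lambda}+o(1)\Big)\ell.\]
Choose $L$ large, then $\lambda$ large, and then $\eps$ small. Since $P(\lambda s,\lambda M_s)\leq P(s,s^{\delta-1})$, we obtain
\begin{equation}\label{eq:upper}
E\leq\int P(s,s^{\delta-1})\,\frac{ds}s+\frac\ell A.
\end{equation}
In particular $E\leq(\alpha+1)\ell\leq C_S\ell$.

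\medskip\noindent\textit{Lower bound.}
By \eqref{eq:norms},
\[\int_S\ol U\varphi\leq C\delta^{-1}e^K\eps^{4\delta}=o(1).\]
It follows from \eqref{eq:trudinger} that $\int_S\ol U\leq C_S\ell/\sqrt A$. Let $c_o$ be the mean value of $\ol U$ on the circle of radius $r_0$ about $o\in\Sigma$. By the trace and Poincar\'e inequalities, $c_o$ differs from $\int_S\ol U$ by at most $C\sqrt E=o(\ell)$. Hence $c_o\leq C_S\ell/\sqrt A$ for small $\eps$.

On the other hand, $\ol U=\ell$ on each disc $D(o,\eps^A/2)$. Apply \eqref{eq:annulus} at every marked point. Since $\log(2r_0\eps^{-A})\leq A\ell/(A-4)$, we find
\[E\geq\sum_{o\in\Sigma}\frac{\alpha_o(\ell-c_o)^2}{\log(2r_0\eps^{-A})}\geq\Big(\alpha-\frac{C_S}{\sqrt A}\Big)\ell.\]
Together with \eqref{eq:upper}, this proves the proposition.
\end{proof}

For the constant weight, the average over the scales can be removed.

\begin{corollary}\label{cor:survival}
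Let $\varphi=1$. For every $0<\nu<1$, we have $P(s,s^{-\nu})\to\alpha$ as $s\to0$.
\end{corollary}
\begin{proof}
Let $\delta=(1-\nu)/2$, and write $P(s_0,s_0^{-\nu})=\alpha-d$. For $s_0\leq s\leq s_0^{1-\delta}$ we have $s^{\delta-1}\geq s_0^{-\nu}$, and hence $P(s,s^{\delta-1})\leq\alpha-d$. Apply Proposition \ref{prop:main} with $\eps=s_0^{1/A}$. The scales just considered make up a proportion at least $\delta$ of the range, so $d\delta\leq C_0/\sqrt A$ for small $s_0$. Finally, $A$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coding}]
Take $x=o$, so that $\Sigma$ is the set of vertices, and take $\varphi=1$. Fix $0<\eta<1/4$. We say that a property holds for \textit{most} rays if the measure of the exceptions tends to $0$ as $T\to\infty$.

By Corollary \ref{cor:survival}, most rays $a$ belong to $F(T^{-1-\eta},2T)$. The free rectangle of such a ray contains a sector of radius $T$ and angle $T^{-2-\eta}$ about $a$. Thus $|I_T(a)|\geq T^{-2-\eta}$.

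Next let $s=T^{-1+\eta}$. By Corollary \ref{cor:survival} and \eqref{eq:volume}, most rays $a$ belong to $F(s,T^{1-2\eta})$ but not to $F(s,T/2)$. The maximal free rectangle of such a ray ends at a vertex $(t,y)$ with $T^{1-2\eta}\leq t<T/2$ and $|y|<s$. The segment from the origin to this vertex is a generalised diagonal. So $a$ lies within $T^{-2+3\eta}$ of an end of $I_T(a)$. In an interval longer than $T^{-2+4\eta}$, the proportion of such directions is at most $2T^{-\eta}$. Hence $|I_T(a)|\leq T^{-2+4\eta}$ for most $a$.

This proves the convergence in measure, and it shows that there are at least $cT^{2-4\eta}$ intervals. For convex $Q$, Cassaigne, Hubert and Troubetzkoy \cite[Theorem 1.1]{CHT} proved that $p(n)=\sum_{i<n}N_c(i)$. Here $N_c(i)$ counts the generalised diagonals with at most $i$ links, up to a convention on vertices and edges. A trajectory of length $T$ has at most $C(T+1)$ links, so $N_c(i)\geq ci^{2-4\eta}$ for large $i$. Since $\eta$ is arbitrary, the bound on $p(n)$ follows.
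\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We define illumination on $S$ by geodesics which meet no vertex between their ends. The projection $S\to Q$ is surjective and $1$-Lipschitz, and if two points of $Q$ do not illuminate each other, then neither do any of their lifts. It is therefore enough to prove the theorem on $S$.

Let $\alpha_*$ be the minimum of $2\pi$ and the cone angles of $S$. Fix $A\geq8$ such that $C_0/\sqrt A\leq\alpha_*/2$; this choice depends only on $S$. To obtain both parts of the theorem, we allow the source to move slightly. If $x$ is not a vertex, put
\[\CD_\rho(x)=\bigcup_{x'\in D(x,\rho^{5A})}\CD(x').\]
If $x$ is a vertex, put $\CD_\rho(x)=\CD(x)$.

\begin{proposition}\label{prop:cover}
Let $0<\eta<1$, and let $\rho$ be small enough in terms of $S$, $r_0$ and $\eta$. Then $\CD_\rho(x)$ can be covered by at most $\rho^{-\eta}$ discs of radius $\rho$.
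\end{proposition}
\begin{proof}
Among the points of $\CD_\rho(x)$ at distance at least $\rho$ from $\Sigma$, choose a maximal $\rho$-separated set $z_1,\dots,z_n$. Then $n+|\Sigma|$ discs of radius $\rho$ cover $\CD_\rho(x)$. We may assume $n\geq1$.

\medskip\noindent\textit{A weight concentrated near the dark points.}
For a suitable $c>0$, the discs $D_i=D(z_i,c\rho)$ are disjoint Euclidean discs. Let $\varphi_i$ be the multiple of $(c\rho-\operatorname{dist}(\cdot,z_i))_+$ with integral $1$. For small $\rho$, the function
\[\varphi=\rho+\frac{1-\rho}n\sum_{i=1}^n\varphi_i\]
is an $\eps$-weight with $\eps=\rho^5$. Apply Proposition \ref{prop:main} with $\delta=\eta/(20A)$. We obtain a scale $s\in[\rho^{5A},\rho^{20}]$ such that $P(s,M)\geq\alpha-\alpha_*/2$, where $M=s^{\delta-1}$. Hence the set $F_x$ of rays in $F(s,M)$ which start at $x$ has measure at least $\alpha_*/2$.

\medskip\noindent\textit{A function carried by the light.}
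Fix a non-zero smooth function $\zeta\geq0$ supported in $(1/4,3/4)$. Define
\[w([a,t,y])=\psi(4y/s)\,\zeta\big(m_a(t)/M\big)\]
for $a\in F_x$, $|y|<s/2$ and $0<m_a(t)<M$, and let $w=0$ elsewhere. This is well defined by Lemma \ref{lem:coordinates}(3). The support of $w$ stays at distance more than $s/8$ from the sides of these rectangles. So $w$ is admissible, and its derivatives can be computed in the coordinates $(t,y)$. They satisfy $\|Xw\|_-^2\leq Cs/M$ and $\|Yw\|_+^2\leq CM/s$. By Lemma \ref{lem:energy}, inequality \eqref{eq:dual} and direct integration,
\begin{equation}\label{eq:w}
\int_S|\nabla\ol w|^2\leq C,\qquad\int_S\ol w\varphi\geq csM=cs^\delta\geq c\rho^{\eta/4}.
\end{equation}

We claim that $\ol w=0$ on each disc $D(z_i,s/8)$. Otherwise $z_i$ lies in the free rectangle $(0,T)\times(-s,s)$ of some ray from $x$, and so $x$ illuminates $z_i$. If $x$ is not a vertex, we can add to this rectangle the disc of radius $s$ about the origin. The union is convex and its image contains no vertex, so every point of $D(x,s)$ illuminates $z_i$. As $s\geq\rho^{5A}$, this contradicts $z_i\in\CD_\rho(x)$.

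\medskip\noindent\textit{Counting the dark points.}
By the claim and \eqref{eq:annulus}, the mean value of $\ol w$ on any circle about $z_i$ in $D_i$ is at most $C\sqrt{\log(1/s)}\,\|\nabla\ol w\|_{L^2(D_i)}$. Since $\varphi_i$ is radial, the same bound holds for $\int\ol w\varphi_i$. The discs $D_i$ are disjoint, so the Cauchy--Schwarz inequality and \eqref{eq:w} give
\[c\rho^{\eta/4}\leq\int_S\ol w\varphi\leq C\rho+C\sqrt{\frac{\log(1/s)}n}.\]
Thus $n\leq C\rho^{-\eta/2}\log(1/\rho)$, and $n+|\Sigma|\leq\rho^{-\eta}$ for small $\rho$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Since $\CD(x)\subset\CD_\rho(x)$, statement (1) follows from Proposition \ref{prop:cover}.

Illumination is a symmetric relation. Hence the points $x'$ for which (2) fails form the set $\bigcup_{z\in\CD(x)}\CD(z)$. By (1), the finitely many vertices $z$ contribute a set of dimension zero. The rest of $S$ is a countable union of compact sets $Z$ containing no vertex. It is therefore enough to show, for each such $Z$, that
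\[W=\bigcup_{z\in\CD(x)\cap Z}\CD(z)\]
has box dimension zero.

Fix $0<\eta<1$. By (1), for small $\rho$ the set $\CD(x)\cap Z$ is covered by at most $\rho^{-\eta}$ discs of radius $\rho^{5A}$ with centres $x_i\in Z$. Then $W\subset\bigcup_i\CD_\rho(x_i)$. A single value of $r_0$ serves for all sources in $Z$, so Proposition \ref{prop:cover} applies to all the $x_i$ at once. Thus $W$ is covered by at most $\rho^{-2\eta}$ discs of radius $\rho$. This proves (2).
\end{proof}

\appendix
\section*{Appendix. Proof of Lemma \ref{lem:near}}

Write $M=M_s$, $M'=M_{s'}$ and $\omega=\omega(s)$. Both $s'/s$ and $M'/M$ lie in $[1/L,L]$. Put
\[G=F(\lambda s,\lambda M),\qquad G'=F(s/\lambda,M/\lambda),\]
so that $G\subset G'$ and $\omega=|G'\setminus G|+1/\lambda$. As $\eps\to0$, the weight varies by a factor $1+o(1)$ over distances $2\lambda s$, and every segment of mass at least $M/\lambda$ has length at least $1$. Since $\omega\geq1/\lambda$, errors $o(1)$ can be absorbed in $\omega$.

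Call a change of $Xu_s$ \textit{permitted} if its squared norm $\|\cdot\|_-^2$ is at most $C_L\omega s/M$. Call a change of $Yu_{s'}$ permitted if its squared norm $\|\cdot\|_+^2$ is at most $C_L\omega M/s$. By \eqref{eq:dual} and \eqref{eq:norms}, permitted changes alter $B(u_s,u_{s'})$ by at most $C_L\sqrt\omega$. Call a subset of $V$ \textit{negligible} if its $\varphi\mu$-measure is at most $C_L\omega sM$. A change supported on a negligible set is permitted if it is bounded by $C_L\varphi/M$ in the first case, or by $C_L/s$ in the second.

\paragraph{Discarding the rays outside $G$.}

By Lemma \ref{lem:coordinates}(3), the set
\[\CT=\{[a,t,y]\mid a\in G,\ 0<m_a(t)<2LM,\ |y|<2Ls\}\]
is parametrised injectively. A vector of $\CT$ travels a mass at least $(\lambda-2L)M/2$ before it next visits $\Gamma_{2Ls}$. For almost every vector of $\iota\CT$, this mass is at most $4LM$. Hence $\CT$ and $\iota\CT$ are disjoint up to a null set.

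Let $\sigma$ be $s$ or $s'$. Let $N_\sigma$ be the set where $v_\sigma^+\neq0$ and the last visit $[a,0,y]$ to $\Gamma_\sigma$ has $a\notin G$. If a vector of $N_\sigma$ has $|y|<\sigma-s/\lambda$ and $m_a(t)>M/\lambda$, then $a\in G'$ by Lemma \ref{lem:coordinates}(1). So every vector of $N_\sigma$ satisfies at least one of
\[\sigma-s/\lambda\leq|y|<\sigma,\qquad m_a(t)\leq M/\lambda,\qquad a\in G'\setminus G.\]
It follows from Lemma \ref{lem:coordinates}(2) that $N_\sigma$ is negligible.

If instead $v_\sigma^+\neq0$ and $a\in G$, then the next visit to $\Gamma_\sigma$ is so far away that $v_\sigma^+\circ\iota=0$. Thus, outside $N_\sigma\cup\iota N_\sigma$, the function $v_\sigma$ equals
\[\mathbf1_{|y|<\sigma}\ \chi\big(m_a(t)/M_\sigma\big)\]
on $\CT$, equals the flip of this on $\iota\CT$, and vanishes elsewhere. Outside the same set, $Xv_\sigma$ is obtained almost everywhere by differentiating this formula.

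Now apply the convolution \eqref{eq:average}. Up to permitted changes, we get $Xu_s=f-f\circ\iota$ and $Yu_{s'}=g-g\circ\iota$, where $f$ and $g$ vanish outside $\CT$ and are given on $\CT$ by
\[f=\frac{\varphi(a(t))}M\,\chi'\Big(\frac{m_a(t)}M\Big)\psi\Big(\frac ys\Big),\qquad g=\frac1{s'}\,\chi\Big(\frac{m_a(t)}{M'}\Big)\psi'\Big(\frac y{s'}\Big).\]

\paragraph{Passing to polar coordinates.}

For $z\in S$, let $\CG(z)$ be the set of initial segments of rays of $G$ which end at $z$ and have mass in $[8M/\lambda,2LM]$. For $\gamma\in\CG(z)$, denote by $b$ its ray, by $r$ its length, by $m$ its mass, and by $\theta_\gamma$ its direction at $z$. Put $\beta=\theta-\theta_\gamma$. If $r|\beta|\leq2Ls$, then
\begin{equation}\label{eq:polar}
(z,\theta)=[\,b+\beta,\ r\cos\beta,\ -r\sin\beta\,],\qquad d\mu=r\,dr\,db\,d\beta.
\end{equation}
On the fibre over $z$, define
\[f_\gamma=\frac{\varphi(z)}M\,\chi'\Big(\frac mM\Big)\psi\Big(\frac{r\beta}s\Big),\qquad g_\gamma=-\frac1{s'}\,\chi\Big(\frac m{M'}\Big)\psi'\Big(\frac{r\beta}{s'}\Big).\]
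Both functions are supported in $r|\beta|\leq2Ls$, well inside the arc $J_\gamma=\{r|\beta|\leq\lambda s/8\}$.

The arcs $J_\gamma$ and $\iota J_\gamma$, for $\gamma\in\CG(z)$, are pairwise disjoint. Indeed, suppose an arc of $\gamma$ meets an arc of $\gamma'\neq\gamma$, where $\gamma'$ has length $r'\leq r$. At $z$, the segment $\gamma'$ makes an angle at most $\lambda s/(4r')$ with the line of $\gamma$. Traced back from $z$, it therefore stays within $\lambda s/4$ of that line. If it runs backwards along $\gamma$, it ends at a positive value of $t$, since $r'\leq r$ and $\gamma'\neq\gamma$. If it runs forwards, it ends before the ray $b$ reaches mass $5LM$. In both cases it ends inside the free rectangle of $b\in G$. This is impossible, because its end is a marked point.

We claim that replacing $f$ and $g$ by $\sum_\gamma f_\gamma$ and $\sum_\gamma g_\gamma$ is permitted. By disjointness, the sums obey the same bounds $C_L\varphi/M$ and $C_L/s$ as $f$ and $g$. Consider a vector at which one of these four functions is non-zero. It has coordinates $(a,t,y)$ and $(b,r,\beta)$ related by \eqref{eq:polar}, and at least one of $a$ and $b$ lies in $G$.

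The vectors of mass less than $16M/\lambda$ form a negligible set. For the others, the rays $a$ and $b$ stay within $2Ls$ of each other up to that mass. As one of them lies in $G$, both lie in $G'$. The vectors for which $a$ or $b$ lies in $G'\setminus G$ again form a negligible set, by the two expressions for $d\mu$. If both lie in $G$, then
\[y=-r\beta(1+o(1)),\qquad m_a(t)=m(1+o(1)),\qquad\varphi(a(t))=\varphi(z)(1+o(1)).\]
Hence $f-f_\gamma=o(\varphi/M)$ and $g-g_\gamma=o(1/s)$ there, on a set of $\varphi\mu$-measure at most $C_LsM$. The claim follows.

\paragraph{The computation on a fibre.}

It remains to compute
\[\int_S\int_0^{2\pi}\sum_{\gamma'\in\CG(z)}(f_{\gamma'}-f_{\gamma'}\circ\iota)\ \sum_{\gamma\in\CG(z)}H(g_\gamma-g_\gamma\circ\iota)\ d\theta\,dz.\]
We use the following consequence of the area formula and of $dm=\varphi\,dr$. For any bounded measurable function $\Phi$,
\begin{equation}\label{eq:area}
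\int_S\sum_{\gamma\in\CG(z)}\frac{\varphi(z)}r\,\Phi(m)\,dz=|G|\int_{8M/\lambda}^{2LM}\Phi(m)\,dm.
\end{equation}

The function $g_\gamma$ has integral zero on the fibre. So $|Hg_\gamma|\leq C_Ls/(r\beta)^2$ outside $J_\gamma$, where we take $|\beta|\leq\pi$. Its integral over the complement of $J_\gamma$ is at most $C_L/(\lambda r)$. Apart from $f_\gamma$, all the functions $f_{\gamma'}$ and $f_{\gamma'}\circ\iota$ are supported in that complement, and the sum of their absolute values is at most $C\varphi(z)/M$. The same reasoning applies to $g_\gamma\circ\iota$. By \eqref{eq:area}, the terms which involve two different arcs contribute at most $C_L/\lambda$ in total.

Since $H$ commutes with $\iota$, the remaining terms on the fibre add up to $2\sum_\gamma\int f_\gamma Hg_\gamma\,d\theta$. The kernel of $H$ is $1/(\pi\beta)+O(|\beta|)$. In the variable $\upsilon=r\beta/s$, the operator $H$ thus becomes the Hilbert transform of the line, up to an error $o(1)$. That transform, composed with differentiation, is the Fourier multiplier $|\xi|$. Moreover,
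\[g_\gamma=-\frac1s\,\chi\Big(\frac m{M'}\Big)\frac{d}{d\upsilon}\psi(\upsilon/\tau).\]
Plancherel's identity now gives
\[\int f_\gamma Hg_\gamma\,d\theta=-\frac{\varphi(z)}{rM}\,\chi'\Big(\frac mM\Big)\chi\Big(\frac m{M'}\Big)\big(k(\tau)+o(1)\big).\]
Finally, $M/M'=\tau^{1-\delta}$ and $\chi'$ is supported in $[1/2,1]$. By \eqref{eq:area}, these terms contribute $2j(\tau)k(\tau)|G|+o(1)$. Since $|G|=P(\lambda s,\lambda M)$, the lemma is proved. \qed

\end{document}
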